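\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\fl}[1]{\lfloor#1\rfloor}

\begin{document}

\title{Kolmogorov's uniform limit theorem on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Kolmogorov proved in 1956 that the $n$-fold convolution of any distribution
  on the line is close to an infinitely divisible law, with an error bound that
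  does not depend on the distribution.

  We prove this theorem for random walks on every simply connected nilpotent
  Lie group. The $n$-step law is within $Cn^{-c}$ of the law of an explicit
  L\'evy process, uniformly over all step distributions and all semialgebraic
  sets of bounded complexity. No moment, symmetry, centering or non-degeneracy
  condition is needed. On the affine group of the line the statement is false.
\end{abstract}

\maketitle

\section{Introduction}

A limit theorem for sums of independent random variables usually starts from an
assumption on the tails and a normalization suited to it. Kolmogorov's first
uniform limit theorem~\cite{Kol} needs neither. For every probability measure
$\mu$ on $\R$ and every $n$, there is an infinitely divisible law whose
distribution function differs from that of $\mu^{*n}$ by at most $Cn^{-1/5}$,
where $C$ is an absolute constant. Le~Cam~\cite{LeC} showed that a shifted
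compound Poisson law achieves $n^{-1/3}$, Presman~\cite{Pre} treated $\R^k$, and
Arak found the optimal order $n^{-2/3}$ on the line. See Arak and
Zaitsev~\cite{AZ} and \v{C}ekanavi\v{c}ius and Novak~\cite{CN} for the history,
and G\"otze and Zaitsev~\cite{GZ} for related bounds on convex polyhedra.

The programme of carrying the classical limit theorems over to non-commutative
groups goes back to Grenander~\cite{Gre}, and much of it has been achieved for
nilpotent groups. The central limit theorem is due to Tutubalin~\cite{Tut},
Cr\'epel and Raugi~\cite{CR} and, for walks with drift in general, B\'enard and
Breuillard~\cite{BB}. Stable limits are studied by Chen, Kumagai, Saloff-Coste,
Wang and Zheng~\cite{CKSWZ}. For limits in rough path topologies see Breuillard,
Friz and Huesmann~\cite{BFH} and Chevyrev~\cite{Che}. Each of these results
assumes moments, regular tails or the convergence of a normalized array. To our
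knowledge, whether Kolmogorov's theorem holds has remained open for every
non-abelian nilpotent group, the Heisenberg group included. We show that it
holds on all simply connected ones.

There is good reason to doubt this at first. The classical proofs remove the
drift by a translation, and then reorder the summands so that the large ones
smooth out the errors made on the small ones. Neither step is available in a
group. A large increment conjugates everything that follows it. A small error can
therefore be magnified by an arbitrary amount, which depends on the moment at
which it is made. On the affine group of the line the theorem does fail, see
Proposition~\ref{prop:affine}.

We couple the walk with a L\'evy process so that, apart from the exact timing of
the large increments, one product is obtained from the other by inserting a
number of small factors. The main task is to show that such insertions hardly
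change a polynomial of the product, \emph{relative to its own value}. For
insertions at typical times this follows from a resampling inequality. To reach
all times we use nilpotency. Moving an insertion from a typical time to an
arbitrary one costs one further insertion, on a coarser scale, and sufficiently
many insertions annihilate the product.

Several ingredients have precedents. Splitting the increments into small and
large ones, and centering by a truncated mean, go back to Kolmogorov and Le~Cam.
Conjugating by the drift, which leaves independent but non-identically
distributed increments, is standard, see~\cite{BB}. We estimate such products
level by level with martingale inequalities, as Bayer and
Friz~\cite[Section~4]{BF} do in step two. Normalization by truncated second
moments of linear functionals appears in Hahn and Klass~\cite{HK}. The principle
that a polynomial is rarely much smaller than its derivative is Kane's strong
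anticoncentration~\cite{Kan1,Kan2}. We prove the version we need by combining
the antichain argument of Erd\H{o}s~\cite{Erd} with an induction on the degree;
compare Meka, Nguyen and Vu~\cite{MNV}.

\section{Random walks and the accompanying L\'evy processes}
\label{sec:setting}

Let $G$ be a connected, simply connected nilpotent Lie group with Lie algebra
$\mathfrak g$. A \emph{polynomial of degree at most $d$} on $G$ is a function
$\varphi$ such that $\varphi\circ\exp$ is a real polynomial of degree at most $d$
on $\mathfrak g$. Given a probability measure $\mu$ on $G$, let $g_1,g_2,\ldots$
be independent with law $\mu$, and put
\[
  S_0=1,\qquad S_t=g_1g_2\cdots g_t .
\]

For $a\in G$ and $s\in\R$ write $a^s=\exp(s\log a)$ and $x^{[s]}=a^sxa^{-s}$. Let
$\tau_1<\tau_2<\cdots$ be a Poisson process of rate one, with independent marks
$\tilde g_i$ of law $\mu$. The \emph{accompanying process with centre $a$} is
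\begin{equation}
  \label{eq:accompanying}
  X_t=\Big(\prod_{\tau_i\le t}(\tilde g_ia^{-1})^{[\tau_i]}\Big)\,a^t .
\end{equation}
All products are ordered from left to right. The process follows the
one-parameter group $a^t$, and at time $\tau_i$ it is multiplied on the right by
$\tilde g_ia^{-1}$. It is thus a L\'evy process on $G$, and the law of $X_n$ is
infinitely divisible. On the line, $X_n$ is a shifted compound Poisson variable,
and Le~Cam's theorem~\cite{LeC} reads as follows. We quote it only for comparison.

\begin{proposition}
  For every probability measure $\mu$ on $\R$ and every $n$ there is a centre $a$
  such that $\sup_x\abs{\Prob(S_n\le x)-\Prob(X_n\le x)}\le Cn^{-1/3}$, with an
  absolute constant $C$.
\end{proposition}

\begin{example}
  Let $G=\R^3$ with the Heisenberg product
  \[
    (x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
  \]
  Let $\mu$ give mass $1-1/n$ to $a=(1,0,0)$ and mass $1/n$ to $(1,1,0)$. If the
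  rare value occurs at the steps $t_1,\ldots,t_N$, then
  $S_n=(n,N,\sum_i(t_i-1))$. The walk remembers when its increments occurred. A
  compound Poisson law with jumps $\tilde g_ia^{-1}$, translated by $a^n$
  afterwards, has $z=0$ and is a bad approximation. In
  contrast,~\eqref{eq:accompanying} has $z$ equal to the sum of the times of the
  rare jumps. This is a good approximation for distribution functions, though not
  in total variation.
\end{example}

\begin{example}
  \label{ex:signature}
  Concatenate $n$ independent, identically distributed paths of bounded variation
  in $\R^k$. By Chen's identity, the iterated integrals of the concatenation up to
  order $m$ are polynomials of a random walk on the free nilpotent group
  $G^m(\R^k)$. In particular, this applies to the L\'evy area of a random walk in
  $\R^k$ with arbitrary step distribution.
\end{example}

It is convenient to make polynomials linear. Let $\cN$ be the algebra of strictly
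upper triangular real matrices of size $r+1$, and let $M=\dim\cN$. Every product
of $r+1$ elements of $\cN$ vanishes.

\begin{lemma}
  \label{lem:linear}
  Given $G$ and $d\ge1$, there is an $r\ge1$ and a realization of $G$ as a
  connected Lie subgroup of $1+\cN$ in which every polynomial of degree at most
  $d$ is the restriction of a linear functional on $\R1\oplus\cN$.
\end{lemma}

\begin{proof}
  The group $G$ embeds in the unipotent upper triangular matrices of some size
  $k$, see~\cite[Section~1.1]{CG}. The logarithm is a polynomial of degree less
  than $k$ in the entries. Since the diagonal entries are $1$, a polynomial of
  degree at most $d$ on $G$ is a linear function of the Kronecker power
  $g^{\otimes dk}$. The map $g\mapsto g^{\otimes dk}$ is an injective homomorphism
  into unipotent upper triangular matrices.
\end{proof}

\section{The main result}

Our main theorem is a coupling which preserves, with high probability, the value
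of any given polynomial up to a small relative error.

\begin{theorem}
  \label{thm:main}
  Let $G$ be a connected, simply connected nilpotent Lie group and let $d\ge1$.
  There are $C,c>0$, depending only on $G$ and $d$, with the following property.
  For every probability measure $\mu$ on $G$ and every $n\ge1$, there are a centre
  $a\in G$ and a coupling of $S_n$ with $X_n$ such that
  \[
    \Prob\Big(\abs{\varphi(X_n)-\varphi(S_n)}>n^{-1/10}\abs{\varphi(S_n)}\Big)
    \le Cn^{-c}
  \]
  for every polynomial $\varphi$ of degree at most $d$.
\end{theorem}

The centre and the coupling do not depend on $\varphi$. Kolmogorov's theorem on
$G$ follows at once.

\begin{corollary}
  \label{cor:kolmogorov}
  For the same centre, and every Boolean combination $A$ of the sets
  $\{\varphi_i>0\}$ and $\{\varphi_i=0\}$, where $\varphi_1,\ldots,\varphi_m$ are
  polynomials of degree at most $d$,
  \[
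    \abs{\mu^{*n}(A)-\Prob(X_n\in A)}\le Cm\,n^{-c}.
  \]
  In particular, let $\rho$ be the uniform distance between distribution functions
  in exponential coordinates. Then
  \[
    \sup_\mu\ \inf_{\nu\ \text{infinitely divisible}}\rho(\mu^{*n},\nu)
    \le C(G)\,n^{-c(G)} .
  \]
\end{corollary}

\begin{proof}
  We may assume $n\ge2$. Outside the exceptional event of Theorem~\ref{thm:main},
  the numbers $\varphi_i(X_n)$ and $\varphi_i(S_n)$ are both positive, both
  negative or both zero. Take a union bound over $i$.
\end{proof}

Since the bound is uniform, both the step distribution and the normalization may
vary with $n$. This gives an accompanying laws theorem with no infinitesimality
condition.

\begin{corollary}
  Let $\mu_n$ be arbitrary probability measures on $G$, and let
  $\Phi_n:G\to\R^k$ be polynomial maps of bounded degree. Form $S_n$ and $X_n$
  from $\mu_n$, with the centre given by Theorem~\ref{thm:main}. Then $\Phi_n(S_n)$
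  converges in law if and only if $\Phi_n(X_n)$ does, and the limits agree.
\end{corollary}

\begin{proof}
  By Corollary~\ref{cor:kolmogorov}, the two distribution functions differ by at
  most $Ckn^{-c}$.
\end{proof}

Nilpotency cannot be replaced by solvability. Write the affine group of the line
as $\R^2$ with the product $(s,y)(s',y')=(s+s',\,y+e^sy')$.

\begin{proposition}
  \label{prop:affine}
  Let $\mu$ be uniform on the two points $(-\log3,\pm1)$ of the affine group.
  There is an $\varepsilon_0>0$ such that, for every $n\ge1$ and every L\'evy
  process $X$ on this group, the distribution functions of $\mu^{*n}$ and of $X_1$
  are at uniform distance at least $\varepsilon_0$.
\end{proposition}

\begin{remark}
  Corollary~\ref{cor:kolmogorov} covers random walks on finitely generated
  torsion-free nilpotent groups, with $X$ living on the Malcev completion. It also
  covers the joint law of the iterated integrals in Example~\ref{ex:signature}.
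  The exponent $c$ produced by the proof is small, and we do not determine the
  optimal one. By Arak's lower bound on the line~\cite{AZ}, it is at most $2/3$
  whenever $G$ is non-trivial.
\end{remark}

\section{Polynomials of independent random variables}

In this section we prepare the resampling inequality. We identify a function $q$
on $\{0,1\}^N$ with its multilinear extension. Thus $\partial_iq$ is the
difference between the values at $\sigma_i=1$ and $\sigma_i=0$. We put
$\partial_T=\prod_{i\in T}\partial_i$.

\begin{lemma}
  \label{lem:cube}
  For every $D\ge0$ there are $C>0$ and $c\in(0,1]$ such that the following holds.
  If $q$ has degree at most $D$, if $0<\delta\le1$, and if $\sigma\in\{0,1\}^N$
  and $i\in\{1,\ldots,N\}$ are independent and uniform, then
  \[
    \Prob\big(\abs{\partial_iq(\sigma)}>\delta\abs{q(\sigma)}\big)
    \le C\delta^{-1}N^{-c}.
  \]
\end{lemma}

\begin{proof}
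  The case $D=0$ is trivial. Let $D\ge1$, let $c'$ be the exponent for $D-1$, and
  put $m=\lceil N^{c'/(D+2)}\rceil$. We generate $i$ by choosing a uniform
  $m$-subset $I$ and then a uniform element of $I$. Call $(\sigma,I)$ good if
  \[
    \abs{\partial_j\partial_Tq(\sigma)}\le\frac1{4m}\abs{\partial_Tq(\sigma)}
    \qquad\text{for all }\emptyset\ne T\subset I,\ j\in I\setminus T.
  \]
  Only sets with $\abs T<D$ can violate this. We apply the induction hypothesis to
  $\partial_Tq$ and use $\Prob(T\cup\{j\}\subset I)\le(m/N)^{\abs T+1}$. This shows
  that $(\sigma,I)$ fails to be good with probability at most
  $Cm^{D+1}N^{-c'}\le C/m$.

  Now condition on $I$ and on the coordinates outside $I$, and suppose that the
  resulting subcube contains a good point $\sigma^*$. Put
  $w_j=\partial_jq(\sigma^*)$ for $j\in I$. Taylor expansion around $\sigma^*$
  gives, on the whole subcube,
  \[
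    \abs{\partial_jq-w_j}\le\Big(\big(1+\tfrac1{4m}\big)^m-1\Big)\abs{w_j}
    \le\tfrac13\abs{w_j}.
  \]
  After reflecting and relabelling coordinates we may assume $I=\{1,\ldots,m\}$
  and $w_1\ge\cdots\ge w_m\ge0$. If $w_i=0$, the event in the lemma is empty.
  Otherwise it implies $\abs q<4w_i/(3\delta)$.

  Fix the coordinates beyond $i$. Raising any of the first $i$ coordinates
  increases $q$ by at least $2w_i/3$. So the preimage of a half-open interval of
  that length is an antichain in $\{0,1\}^i$. By Sperner's theorem it has
  probability at most $\binom{i}{\fl{i/2}}2^{-i}\le i^{-1/2}$. We need at most
  $C/\delta$ such intervals. Averaging over $i$ gives $C\delta^{-1}m^{-1/2}$, and
  the lemma follows with $c=c'/(2D+4)$.
\end{proof}

A polynomial $F$ on $(1+\cN)^n$ is \emph{multi-affine} if it is affine in each of
its $n$ arguments. We write $\partial_tF(g):\cN\to\R$ for its linear part in the
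$t$-th argument. A random subset of $\{1,\ldots,n\}$ has \emph{density} $p$ if it
contains each index independently with probability $p$.

\begin{lemma}
  \label{lem:gradient}
  There are $C>0$ and $c_*\in(0,1]$, depending only on $r$, such that the
  following holds. Let $F$ be multi-affine of total degree at most $r$. Let
  $g=(g_t)$ and $g'=(g'_t)$ have law $\mu^{\otimes n}$, let $T$ have density $1/N$
  for an integer $N\ge1$, and let $g,g',T$ be independent. Then
  \[
    \Prob\Big(\sum_{t\in T}\big(\partial_tF(g)(g'_t-g_t)\big)^2>N\,F(g)^2\Big)
    \le CN^{-c_*}.
  \]
\end{lemma}

\begin{proof}
  Let $g^T$ be obtained from $g$ by substituting $g'_t$ for $g_t$ at all $t\in T$.
  We first show that
  \begin{equation}
    \label{eq:resample}
    \Prob\big(\abs{F(g^T)}>2\abs{F(g)}\big)\le CN^{-c}.
  \end{equation}
  Take two independent samples $g^0,g^1$ and give each index an independent
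  uniform label in $\{1,\ldots,N\}$. Use one fair bit per label to choose between
  $g^0$ and $g^1$ on that label class. Given the samples and the labels, $F$ is a
  polynomial of degree at most $r$ in the $N$ bits. Flipping a uniformly chosen bit
  produces a pair with the law of $(g,g^T)$. Hence~\eqref{eq:resample} follows
  from Lemma~\ref{lem:cube} with $\delta=1$.

  Next we use one fair bit for each index of $T$. Put $g_t=g_t^{\sigma_t}$ and
  $g'_t=g_t^{1-\sigma_t}$ for $t\in T$, and $g_t=g^0_t$, $g'_t=g^1_t$ otherwise.
  Given $T,g^0,g^1$, we have $F(g)=q(\sigma)$ for a polynomial $q$ of degree at
  most $r$ on $\{0,1\}^T$, and
  \[
    \partial_tq(\sigma)=\pm\,\partial_tF(g)(g'_t-g_t).
  \]
  Let $\sigma'$ be an independent copy of $\sigma$. Then $q(\sigma')=F(g^{T'})$,
  where $T'=\{t\in T:\sigma_t\ne\sigma'_t\}$ has density $1/(2N)$ and is
  independent of $(g,g')$. Bonami's inequality $\norm q_4^4\le9^r\norm q_2^4$,
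  see~\cite[Chapter~9]{ODo}, and the Paley--Zygmund inequality show that
  $\abs{q(\sigma')}\ge\norm q_2/2$ with conditional probability at least
  $9^{-r}/2$. Together with~\eqref{eq:resample} for $2N$, this gives
  \[
    \Prob\big(\abs{q(\sigma)}<\norm q_2/4\big)\le CN^{-c}.
  \]
  On the other hand, the Walsh expansion gives
  $\sum_t\norm{\partial_tq}_2^2\le4r\norm q_2^2$. By Markov's inequality,
  $\sum_t\partial_tq(\sigma)^2$ exceeds $N\norm q_2^2/16$ with probability at most
  $64r/N$. The lemma follows.
\end{proof}

\section{Random walks without moment conditions}
\label{sec:norms}

From now on $G\subset1+\cN$ as in Lemma~\ref{lem:linear}. Constants $C,c>0$ depend
only on $r$ and may change from line to line. We start with a moment estimate. For
random elements $x_1,\ldots,x_m$ of a normed space, put
\[
  \omega(x)=\sum_i\big(\norm{\E x_i}+\E\norm{x_i}^2\big).
\]

\begin{proposition}
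  \label{prop:moment}
  Let $(x_i,x'_i)$, $i\le m$, be independent pairs in a subalgebra of $\cN$ that
  carries a submultiplicative norm. Put $W_j=\prod_{i\le j}(1+x_i)$ and
  $W'_j=\prod_{i\le j}(1+x'_i)$. If $\omega(x),\omega(x')\le\ell$ with $\ell\ge1$,
  and $\omega(x-x')\le\varepsilon\le\ell$, then
  \[
    \E\max_j\norm{W_j-1}^2\le C\ell^{2r},\qquad
    \E\max_j\norm{W_j-W'_j}^2\le C\ell^{2r-1}\varepsilon .
  \]
  The constant does not depend on the norm.
\end{proposition}

\begin{proof}
  Extend the norm by $\norm{s1+x}=\abs s+\norm x$. Let $H_i$ be a function of the
  pairs with index less than $i$, and let $y_i$ be a function of the $i$-th pair.
  Then
  \[
    \E\max_j\Big\lVert\sum_{i\le j}H_iy_i\Big\rVert^2
    \le C\big(\omega(y)+\omega(y)^2\big)\,\E\max_i\norm{H_i}^2 .
  \]
  Indeed, the terms $H_i\,\E y_i$ are bounded by the triangle inequality. The
  remaining terms are martingale differences, and Doob's inequality applies in a
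  Euclidean norm. By John's theorem we may choose that norm within a factor
  $\sqrt M$ of the given one.

  Write $W_j=\sum_{k=0}^rW_j^{k}$, where $W^0_j=1$ and
  $W^k_j=\sum_{i\le j}W^{k-1}_{i-1}x_i$, and similarly for $W'$. Induction gives
  $\E\max_j\lVert W_j^k\rVert^2\le C\ell^{2k}$. Since
  \[
    W_j^k-W_j'^k=\sum_{i\le j}\big(W^{k-1}_{i-1}-W'^{k-1}_{i-1}\big)x_i
    +\sum_{i\le j}W'^{k-1}_{i-1}(x_i-x'_i),
  \]
  a second induction gives
  $\E\max_j\lVert W_j^k-W_j'^k\rVert^2\le C\ell^{2k-1}\varepsilon$.
\end{proof}

To use this for an arbitrary $\mu$, we need norms adapted to $\mu$. The gauge
$\norm\cdot_Q$ of a compact, convex, symmetric set $Q$ is understood to be
infinite off the span of $Q$. A \emph{box} is a set
$\{\sum_ic_iv_i:\max_i\abs{c_i}\le1\}$ with linearly independent generators
$v_i\in\cN$. We allow the box $\{0\}$.

\begin{lemma}
  \label{lem:box}
  Let $Y$ be a random element of $\cN$ and let $0<p<1$. There is a box $Q$ with
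  $\E\min(1,\norm Y_Q^2)\le Mp$ such that every linear functional $\theta$ with
  $\max_Q\abs\theta>M$ satisfies $\E\min(1,\theta(Y)^2)>p$.
\end{lemma}

\begin{proof}
  Choose a subspace $H$ of least dimension with
  $\Prob(Y\notin H)\le p\operatorname{codim}H$. If $H=\{0\}$, take $Q=\{0\}$.
  Otherwise, by minimality, every non-zero $\theta\in H^*$ satisfies
  $\Prob(Y\in H,\ \theta(Y)\ne0)>p$. The set
  \[
    \Theta=\big\{\theta\in H^*:\E[\min(1,\theta(Y)^2);\,Y\in H]\le p\big\}
  \]
  is a closed neighbourhood of $0$. It is bounded, by Fatou's lemma and the
  preceding property. Choose a basis $(\theta_i)$ of $H^*$ in $\Theta$ that
  maximizes the absolute value of the determinant. Let $Q$ be generated by the dual
  basis $(v_i)$.

  On $H$ we have $\norm y_Q=\max_i\abs{\theta_i(y)}$. Hence
  $\E\min(1,\norm Y_Q^2)\le p\operatorname{codim}H+p\dim H=Mp$. By maximality,
  every $\theta\in\Theta$ has $\abs{\theta(v_i)}\le1$ for all $i$, so that
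  $\max_Q\abs\theta\le M$.
\end{proof}

We now fix $\mu$ and $n$, and assume that $n$ is large in terms of $r$. With $c_*$
from Lemma~\ref{lem:gradient}, put $c_0=\min(c_*/2,1/4)$ and define $r+1$ scales by
\[
  L_1=L=n^\gamma,\qquad L_{k+1}=L_k^{c_0/(10r)},\qquad p_k=L_k/n .
\]
The symbol $\Lambda$ denotes a quantity of the form $CL^{A}$, which may change from
line to line. The exponent $A$ depends only on $r$, and not on $\gamma$. Only
finitely many such quantities occur. We choose $\gamma=\gamma(r)>0$ so small that
each of them is at most $n^{1/100}$ for large $n$. \emph{With high probability}
means with probability at least $1-Cn^{-c}$.

\begin{lemma}
  \label{lem:scales}
  There are boxes $K_1\subset\cdots\subset K_{r+1}$, a point $b\in G$ and a
  constant $C_0=C_0(r)$ such that, for $g$ of law $\mu$:
  \begin{enumerate}
  \item[(i)] $\Prob(g-b\notin K_k)\le Cp_k$, and
    $\E[\norm{g-b}_{K_1}^2;\,g-b\in K_1]\le Cp_1$;
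  \item[(ii)] if $\theta$ is linear and $\max_{K_k}\abs\theta>C_0$, then
    $\E\min(1,\theta(g-x)^2)\ge p_k/4$ for every $x\in G$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $g'$ be an independent copy of $g$. Let $Q_k$ be the box of
  Lemma~\ref{lem:box} for $Y=g-g'$ and $p=p_k$. If $\max_{Q_{k+1}}\abs\theta\le1$,
  then $\E\min(1,\theta(Y)^2)\le Mp_{k+1}\le p_k$, and so
  $\max_{Q_k}\abs\theta\le M$. By duality $Q_k\subset MQ_{k+1}$. The boxes
  $K_k=2M^kQ_k$ are therefore nested, and $Q_k+Q_1\subset K_k$.

  By Fubini's theorem there is a $b\in G$ with
  $\E\min(1,\norm{g-b}_{Q_1}^2)\le Mp_1$. This gives the second claim in~(i), and
  also $\Prob(g'-b\in Q_1)\ge1/2$. If $g-b\notin K_k$ and $g'-b\in Q_1$, then
  $Y\notin Q_k$. Hence $\Prob(g-b\notin K_k)\le2Mp_k$.

  For~(ii), take $C_0=2M^{r+2}$ and use
  \[
    \min(1,\theta(Y)^2)\le2\min(1,\theta(g-x)^2)+2\min(1,\theta(g'-x)^2).\qedhere
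  \]
\end{proof}

Call $g$ \emph{$k$-small} if $g-b\in K_k$, and \emph{$k$-large} otherwise. Let $U$
be the law of $g$ conditioned to be $1$-small. The centre in
Theorem~\ref{thm:main} is
\begin{equation}
  \label{eq:centre}
  a=e^{m_0}b,\qquad m_0=\E_U\log(gb^{-1})\in\mathfrak g .
\end{equation}
With $x^{[s]}=a^sxa^{-s}$ as before, define
\[
  Z_k=\big\{(xb^{-1})^{[s]}:\ x\in K_k,\ \abs s\le n\big\}.
\]
Let $B_k$ be the convex hull of all products of one or more elements of $Z_k$. Let
$B_k^{(2)}$ be the convex hull of all products of two or more. The gauge
$\norm\cdot_k$ of $B_k$ is a submultiplicative norm on the subalgebra $\cN_k$
spanned by $B_k$, and $\norm\cdot_{k+1}\le\norm\cdot_k$.

For $x\in\cN$, the map $s\mapsto x^{[s]}$ is a polynomial of degree at most $r$.
Lagrange interpolation at $r+1$ equally spaced points of $[-n,n]$ shows that
$z^{[s]}\in C\operatorname{conv}Z_k$ for $z\in Z_k$ and $\abs s\le n$. Conjugation
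is an automorphism, and non-zero products have at most $r$ factors. This gives the
first of the following bounds, and interpolating once more gives the second:
\begin{equation}
  \label{eq:conj}
  \lVert x^{[s]}\rVert_k\le C\norm x_k,\qquad
  \lVert x^{[s]}-x^{[s']}\rVert_k\le C\,\frac{\abs{s-s'}}n\norm x_k,
  \qquad \abs s,\abs{s'}\le n .
\end{equation}
We shall also use a consequence of nilpotency. Consider a product of at most
$\Lambda$ factors $(1+y_i)^{\pm1}$ with $\norm{y_i}_k\le\Lambda$. It is again of
the form $1+y$ with $\norm y_k\le\Lambda$, because its expansion stops at order
$r$.

Write $ga^{-1}=1+\zeta$ and $gb^{-1}=1+\xi$, so that $1+\zeta=(1+\xi)e^{-m_0}$.
Under $U$ we have $\norm\xi_1\le1$ and $\E_U\norm\xi_1^2\le Cp_1$, by
Lemma~\ref{lem:scales}(i). Hence $\norm{m_0-\E_U\xi}_1\le Cp_1$ and
$\norm{m_0}_1\le C\sqrt{p_1}$. Moreover $\zeta-(\xi-m_0)$ has norm at most
$C(\norm\xi_1^2+\norm{m_0}_1^2)$. It follows that
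\begin{equation}
  \label{eq:centred}
  \norm{\E_U\zeta}_1+\E_U\norm\zeta_1^2\le Cp_1,\qquad
  \lVert ba^{-1}-1\rVert_1\le C .
\end{equation}
Also $\norm\zeta_k\le C$ whenever $g$ is $k$-small.

Cut the set of times $\{0,\ldots,n\}$ between $i-1$ and $i$ whenever $g_i$ is
$k$-large. We call the resulting intervals \emph{$k$-cells}.

\begin{lemma}
  \label{lem:cells}
  With high probability the following holds for all $k\le r+1$. Every $k$-cell has
  at least $nL_k^{-3}$ elements, and for all $t,u$ in the same $k$-cell,
  \[
    S_u=S_t\,(1+w)\,a^{u-t}\qquad\text{with }\norm w_k\le\Lambda .
  \]
\end{lemma}

\begin{proof}
  A shorter cell requires two $k$-large steps within distance $nL_k^{-3}$ of each
  other, or one such step within that distance of an endpoint. This has probability
  at most $C(n^2p_k^2+np_k)L_k^{-3}\le C/L_k$.

  Put $x_i=\zeta_i^{[i-1]}$ if $g_i$ is $1$-small, and $x_i=0$ otherwise.
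  By~\eqref{eq:conj} and~\eqref{eq:centred}, $\omega(x)\le CL$ in the norm
  $\norm\cdot_1$. By Proposition~\ref{prop:moment}, with high probability all the
  partial products satisfy $\norm{W_j-1}_1\le L^{r+1}$. With high probability there
  are also at most $L^2$ steps that are $1$-large. For $t<u$,
  \begin{equation}
    \label{eq:frame}
    a^t\,S_t^{-1}S_u\,a^{-u}=\prod_{t<i\le u}\big(1+\zeta_i^{[i-1]}\big).
  \end{equation}
  If $t$ and $u$ lie in one $k$-cell, the right side splits into at most $2L^2+1$
  factors. Each is either of the form $W_j^{-1}W_{j'}$ or comes from a single
  $k$-small step. So it equals $1+y$ with $\norm y_k\le\Lambda$. Conjugate by
  $a^{-t}$ and use~\eqref{eq:conj}. The case $u<t$ follows by taking inverses.
\end{proof}

\section{Proof of the main results}

Fix a linear functional $\lambda$ on $\R1\oplus\cN$, and put
\[
  f=\lambda(S_n)=\lambda(g_1\cdots g_n).
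\]
This is a multi-affine function of total degree at most $r$. For distinct indices
$u_1,\ldots,u_k$, the derivative $\partial_uf(x_1,\ldots,x_k)$ is obtained by
replacing each $g_{u_i}$ by $x_i\in\cN$. It vanishes if two indices coincide. Call
$u\in\{1,\ldots,n\}^k$ \emph{bad} if
\[
  \max_{x_1,\ldots,x_k\in K_k}\abs{\partial_uf(x_1,\ldots,x_k)}>(ML)^k\abs f .
\]

\begin{lemma}
  \label{lem:typical}
  With high probability, for each $k\le r$ the proportion of bad $k$-tuples is at
  most $L_k^{-c_0/2}$.
\end{lemma}

\begin{proof}
  Let $F$ be any multi-affine function of total degree at most $r$. Let $t$ be
  uniform on $\{1,\ldots,n\}$ and independent of $g=(g_1,\ldots,g_n)$. We claim
  that
  \begin{equation}
    \label{eq:one-step}
    \Prob\Big(\max_{K_k}\abs{\partial_tF(g)}>L\abs{F(g)}\Big)\le CL_k^{-c_0}.
  \end{equation}
  Put $N=\lceil L_k^{1/2}\rceil$. Let $\mathcal T(g)$ be the set of $t$ with
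  $\max_{K_k}\abs{\partial_tF(g)}>C_0\sqrt N\abs{F(g)}$, and fix a $g$ with
  $\abs{\mathcal T(g)}\ge nL_k^{-1/4}$. Choose $s>\sqrt N\abs{F(g)}$ such that
  $\max_{K_k}\abs{\partial_tF(g)}>C_0s$ for all $t\in\mathcal T(g)$. With $g'$ and
  $T$ as in Lemma~\ref{lem:gradient}, the variables
  \[
    \eta_t=\one_{t\in T}\,
    \min\Big(1,\ s^{-2}\big(\partial_tF(g)(g'_t-g_t)\big)^2\Big)
  \]
  are independent and take values in $[0,1]$. By Lemma~\ref{lem:scales}(ii), their
  means add up to at least $nL_k^{-1/4}p_k/(4N)\ge L_k^{1/4}/8$. By Chebyshev's
  inequality, $\sum_t\eta_t\ge1$ with probability at least $1/2$. When this happens,
  the event of Lemma~\ref{lem:gradient} occurs. Therefore
  \[
    \Prob\big(\abs{\mathcal T(g)}\ge nL_k^{-1/4}\big)\le CN^{-c_*}.
  \]
  Since $C_0\sqrt N\le L$, this proves~\eqref{eq:one-step}.

  Now let $u$ be a uniform $k$-tuple. For $j=1,\ldots,k$,
  apply~\eqref{eq:one-step} with $t=u_j$ to each of the functions
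  $F=\partial_{(u_1,\ldots,u_{j-1})}f(v_1,\ldots,v_{j-1})$, where the $v_i$ run
  through the generators of $K_k$. Outside an event of probability $CL_k^{-c_0}$,
  we obtain $\abs{\partial_uf(v_1,\ldots,v_k)}\le L^k\abs f$ for all choices of
  generators. By multilinearity, $u$ is then not bad. Markov's inequality completes
  the proof.
\end{proof}

We now pass from typical times to all times. For $0\le t_1\le\cdots\le t_j\le n$
and $z_1,\ldots,z_j\in\cN$, put
\[
  I(t;z)=\lambda\big(S_{t_1}z_1S_{t_1}^{-1}\cdots S_{t_j}z_jS_{t_j}^{-1}\,S_n\big).
\]
This is $\lambda$ applied to the word $g_1\cdots g_n$ with $z_i$ inserted after the
$t_i$-th letter.

\begin{proposition}
  \label{prop:insert}
  With high probability, $\abs{I(t;z)}\le\Lambda\abs f$ simultaneously for all
  $j\ge1$, all $0\le t_1\le\cdots\le t_j\le n$ and all $z_1,\ldots,z_j\in B_1$.
\end{proposition}

\begin{proof}
  Let $\Gamma_k$ be the supremum of $\abs{I(t;z)}$ over all insertions of $j\ge k$
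  elements of $Z_k$. Then $\Gamma_{r+1}=0$. Times may be repeated, so inserting a
  product amounts to inserting its factors. By multilinearity it is therefore
  enough to bound $\Gamma_1$. We work on the events of Lemmas~\ref{lem:cells}
  and~\ref{lem:typical}, and prove
  \begin{equation}
    \label{eq:descent}
    \Gamma_k\le\Lambda\big(\abs f+\Gamma_{k+1}\big),\qquad 1\le k\le r .
  \end{equation}

  Since $Z_k\subset Z_{k+1}$, insertions of more than $k$ elements contribute at
  most $\Gamma_{k+1}$. So fix $t_1\le\cdots\le t_k$ and $x_1,\ldots,x_k\in K_k$, and
  put $\xi_i=x_ib^{-1}$. We must bound
  \[
    q(s_1,\ldots,s_k)=I\big(t;\,\xi_1^{[s_1]},\ldots,\xi_k^{[s_k]}\big)
  \]
  on $[-n,n]^k$. This is a polynomial of degree at most $r$ in each variable.

  Let $\mathcal C_i$ be the $(k+1)$-cell containing $t_i$. Consider
  $u_1<\cdots<u_k$ such that $u_i-1$ and $u_i$ lie in $\mathcal C_i$, and put
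  $s_i=u_i-1-t_i$. We have
  \[
    \partial_uf(x_1,\ldots,x_k)
    =\lambda\big(S_{u_1-1}x_1S_{u_1}^{-1}\cdots S_{u_k-1}x_kS_{u_k}^{-1}\,S_n\big).
  \]
  Lemma~\ref{lem:cells} gives $w,w'\in\Lambda B_{k+1}$, depending on $i$, with
  \begin{align*}
    S_{u_i-1}\,x_i\,S_{u_i}^{-1}
    &=S_{t_i}\,(1+w)\,\xi_i^{[s_i]}\,(ba^{-1})^{[s_i]}\,(1+w')^{-1}\,S_{t_i}^{-1}\\
    &=S_{t_i}\big(\xi_i^{[s_i]}+e_i\big)S_{t_i}^{-1}.
  \end{align*}
  Here $e_i\in\Lambda B^{(2)}_{k+1}$, by~\eqref{eq:conj} and~\eqref{eq:centred}.
  Multiply out over $i$. Every term containing some $e_i$ is a combination of
  insertions of at least $k+1$ elements of $Z_{k+1}$, at ordered times. Hence
  $\abs{q(s)-\partial_uf(x_1,\ldots,x_k)}\le\Lambda\Gamma_{k+1}$. In particular,
  \begin{equation}
    \label{eq:nodes}
    \abs{q(s)}\le\Lambda\big(\abs f+\Gamma_{k+1}\big)\qquad\text{if $u$ is not bad.}
  \end{equation}

  It remains to find enough such $u$. Put $\ell=nL_{k+1}^{-3}$. Divide each
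  $\mathcal C_i$ into $k$ nearly equal consecutive parts. In the $i$-th part choose
  $r+1$ intervals that avoid the first point of the cell and have lengths and
  mutual distances at least $c\ell$. The intervals chosen for $i$ precede those
  chosen for $i+1$, whether or not the cells coincide. Pick one uniform point in
  each interval, independently. This gives a product grid of $(r+1)^k$ admissible
  tuples $u$. Each of them is bad with probability at most
  \[
    L_k^{-c_0/2}\big(n/(c\ell)\big)^k\le CL_k^{-c_0/5}.
  \]
  So some grid contains no bad tuple. Lagrange interpolation on that grid
  extends~\eqref{eq:nodes} to $[-n,n]^k$, at the cost of a factor
  $C(n/\ell)^{rk}\le\Lambda$. This proves~\eqref{eq:descent}, and iterating it gives
  $\Gamma_1\le\Lambda\abs f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  For bounded $n$ there is nothing to prove. For large $n$, take the
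  centre~\eqref{eq:centre}. In this proof ``small'', ``large'' and $\norm\cdot$
  refer to the scale $k=1$. Let $\beta\le CL/n$ be the probability of a large step.
  The Poisson points in~\eqref{eq:accompanying} split into two independent
  processes: those with large marks, of rate $\beta$, and those with marks of law
  $U$, of rate $1-\beta$.

  \emph{Step 1: the large increments.} Partition $(0,n]$ into windows with integer
  endpoints and lengths between $\sqrt n/2$ and $2\sqrt n$. In a window of length
  $h$, the numbers of large increments of $S$ and of $X$ are binomial and Poisson
  with mean $h\beta$. They can be coupled so that they are equal and at most one,
  except with probability $C(h\beta)^2$. These errors add up to at most
  $CL^2n^{-1/2}$. So with high probability the counts agree and are at most one in
  every window, and the number $N$ of occupied windows is at most $L^2$. We
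  condition on such counts. For other counts the coupling is completed arbitrarily.

  Let the $j$-th occupied window have length $h_j$. Choose $v_j$ uniformly in
  $[0,h_j)$, and let $J_j$ be a step conditioned to be large, all independently.
  Give $X$ the mark $J_j$ at time $v_j$ after the start of the window. Let $J_j$ be
  step number $\fl{v_j}+1$ of the walk in that window. These are the correct
  conditional laws.

  \emph{Step 2: the small increments.} The occupied windows leave $N+1$ stretches,
  some possibly empty. Treat them independently of each other and of the $v_j$ and
  $J_j$. On a stretch of length $\ell$, use the same sequence of $U$-distributed
  increments for both processes. By~\eqref{eq:frame} and~\eqref{eq:accompanying},
  the increments of $S$ and $X$ over the stretch are $Y=Wa^\ell$ and $Y'=W'a^\ell$,
  where
  \[
    W=\prod_{i\le\ell}\big(1+\zeta_i^{[i-1]}\big),\qquad
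    W'=\prod_{\tau_i\le\ell}\big(1+\zeta_i^{[\tau_i]}\big).
  \]
  Here $(\tau_i)$ is an independent Poisson process of rate $1-\beta$.

  By Kolmogorov's maximal inequality, $\max_{i\le2n}\abs{\tau_i-i}\le n^{2/3}$ except
  with probability $Cn^{-1/3}$. Condition on such times, and put
  $x_i=\one_{i\le\ell}\,\zeta_i^{[i-1]}$ and
  $x'_i=\one_{\tau_i\le\ell}\,\zeta_i^{[\tau_i]}$ for $i\le2n$. The two indicators
  differ for at most $Cn^{2/3}$ indices. Hence~\eqref{eq:conj}
  and~\eqref{eq:centred} give
  \[
    \omega(x)+\omega(x')\le CL,\qquad\omega(x-x')\le CLn^{-1/3}.
  \]
  By Proposition~\ref{prop:moment}, we have $\norm{W-W'}\le n^{-1/9}$ and
  $\norm{W-1}\le L^{r+2}$, except with probability $\Lambda n^{-1/9}+CL^{-4}$. In that
  case $Y'=(1+e)Y$ with $\norm e\le\Lambda n^{-1/9}$.

  In the occupied windows, sample the small increments of the two processes
  independently. Each process has at most $n^{2/3}$ of them in a given window, except
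  with probability $2n^{-1/6}$. Given their times, the conjugated increments have
  $\omega\le CLn^{-1/3}\le1$. Apply Proposition~\ref{prop:moment} with $x'=0$, on
  each side of the large increment. Put
  \[
    A_j(v)=(J_ja^{-1})^{[v]}\,a^{h_j}.
  \]
  Except with probability $\Lambda n^{-1/9}$, the increments of $S$ and $X$ over the
  $j$-th occupied window are then of the form
  \[
    (1+e)\,A_j(\fl{v_j})\,(1+\tilde e)\qquad\text{and}\qquad
    (1+e')\,A_j(v_j)\,(1+\tilde e'),
  \]
  where all four errors have norm at most $Cn^{-1/9}$.

  Since $N\le L^2$, all these estimates hold simultaneously with high probability.
  The coupling is now complete, and it does not involve the polynomial.

  \emph{Step 3: comparison.} By Lemma~\ref{lem:linear}, $\varphi$ is the restriction
  of a linear functional $\lambda$. Let $Y_0,\ldots,Y_N$ be the increments of the
  walk over the stretches. For $v\in\R^N$ and $y=(y_0,\ldots,y_{2N})\in\cN_1^{2N+1}$,
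  define
  \[
    \Psi(v,y)=\lambda\Big((1+y_0)\,Y_0\prod_{j=1}^N
    (1+y_{2j-1})\,A_j(v_j)\,(1+y_{2j})\,Y_j\Big).
  \]
  By Step~2, with high probability
  \begin{equation}
    \label{eq:two-values}
    f=\lambda(S_n)=\Psi(\fl v,\varepsilon),\qquad
    \lambda(X_n)=\Psi(v,\varepsilon'),
  \end{equation}
  where all components of $\varepsilon$ and $\varepsilon'$ have norm at most
  $\Lambda n^{-1/9}$.

  Choose an Auerbach basis of $\cN_1$, that is, a basis of unit vectors whose
  coordinate functionals have norm one. Expand
  $\Psi(v,y)=\sum_\alpha\Psi_\alpha(v)y^\alpha$ in these coordinates. The function
  $\Psi$ is affine in each $y_i$ and has total degree at most $r$ in $y$. So there are
  at most $\Lambda$ terms.

  Suppose that $\norm{y_i}\le1$ for all $i$. Then $\Psi(\fl v,y)$ is obtained from
  the word $g_1\cdots g_n$ by inserting at most $2N+1$ factors at endpoints of windows.
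  These factors are $(1+y_i)(1+\varepsilon_i)^{-1}$ or
  $(1+\varepsilon_i)^{-1}(1+y_i)$, and they lie in $1+CB_1$. Expanding and using
  Proposition~\ref{prop:insert}, we get $\abs{\Psi(\fl v,y)}\le\Lambda\abs f$ for all
  such $y$, with high probability. Each coefficient is an alternating sum of at most
  $2^r$ such values, with every $y_i$ either zero or a basis vector. Hence
  \begin{equation}
    \label{eq:coefficients}
    \abs{\Psi_\alpha(\fl v)}\le\Lambda\abs f\qquad\text{for all }\alpha .
  \end{equation}

  Finally we remove the rounding. Each $\Psi_\alpha$ is a polynomial of degree at most
  $r$ in each $v_j$, and its coefficients are independent of $v$. Let $q$ be a
  non-zero polynomial of degree at most $r$ in one variable. Except with probability
  $Cn^{-1/4}$, the point $\fl{v_j}$ is at distance at least $n^{1/4}$ from all complex
  roots of $q$. In that case factorization gives
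  \[
    \abs{q(v_j)-q(\fl{v_j})}\le Cn^{-1/4}\abs{q(\fl{v_j})}.
  \]
  This bound is trivial for $q=0$. Change the $N$ coordinates one at a time,
  conditioning on the others, and take a union bound over $\alpha$. Except with
  probability $\Lambda n^{-1/4}$,
  \begin{equation}
    \label{eq:rounding}
    \abs{\Psi_\alpha(v)-\Psi_\alpha(\fl v)}\le\Lambda n^{-1/4}\abs{\Psi_\alpha(\fl v)}
    \qquad\text{for all }\alpha .
  \end{equation}

  Combining~\eqref{eq:two-values},~\eqref{eq:coefficients} and~\eqref{eq:rounding},
  we obtain with high probability
  \begin{align*}
    \abs{\lambda(X_n)-f}
    &\le\abs{\Psi_0(v)-\Psi_0(\fl v)}
    +\sum_{\alpha\ne0}\Big(\abs{\Psi_\alpha(v)}\abs{(\varepsilon')^\alpha}
    +\abs{\Psi_\alpha(\fl v)}\abs{\varepsilon^\alpha}\Big)\\
    &\le\Lambda n^{-1/9}\abs f\le n^{-1/10}\abs f .
  \end{align*}
  No constant depends on $\mu$ or $\lambda$, and the theorem follows.
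\end{proof}

It remains to justify the counterexample.

\begin{proof}[Proof of Proposition~\ref{prop:affine}]
  Suppose that the distance $\varepsilon$ tends to zero along a sequence of integers
  $n$ and L\'evy processes $X=(s,y)$. The component $s$ is a real L\'evy process, and
  $s_1$ has an atom of mass at least $1-2\varepsilon$ at $-n\log3$. So its
  characteristic function has modulus at least $1-4\varepsilon$ everywhere. If
  $\sigma^2$ is its Gaussian variance and $\Pi$ its L\'evy measure, then
  \[
    \tfrac12\sigma^2\theta^2+\int(1-\cos\theta x)\,\Pi(dx)\le-\log(1-4\varepsilon)
    \qquad\text{for all }\theta .
  \]
  Averaging over $\theta$ in long intervals shows that $\sigma=0$ and that
  $\Pi(\R\setminus\{0\})\le-\log(1-4\varepsilon)$.

  Delete the jumps of $X$ that change $s$. We obtain a L\'evy process
  $\tilde X=(\tilde s,\tilde y)$ with $\tilde s$ deterministic, and $\tilde X_1=X_1$
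  with probability at least $1-4\varepsilon$. The increment $\tilde y_t-\tilde y_u$
  is $e^{\tilde s_u}$ times the second coordinate of $\tilde X_u^{-1}\tilde X_t$. Thus
  $\tilde y$ is stochastically continuous with independent increments, and
  $\tilde y_1$ is infinitely divisible on $\R$.

  The second coordinate of $S_n$ is $\sum_{0\le i<n}\pm3^{-i}$, with independent fair
  signs. Along a subsequence, these sums converge in law to a non-degenerate
  distribution with bounded support, and so does $\tilde y_1$. Weak limits of
  infinitely divisible laws are infinitely divisible, but a non-degenerate law with
  bounded support is not. This is a contradiction.
\end{proof}

\end{document}
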